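\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\mobgp}{{\mathrm{PSL}_2(\mathbb{C})}}
\newcommand{\vol}{\operatorname{vol}}

\title[J{\o}rgensen--Thurston without a volume bound]{A J{\o}rgensen--Thurston theorem for homomorphisms without a volume bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the homomorphisms from a finitely generated group to all Kleinian groups, with torsion allowed and no condition on covolume, factor through finitely many Dehn extensions of lattices. The main step is that every homomorphism from a finitely presented group to a Kleinian group factors through a lattice whose covolume is at most linear in the size of the presentation. The linear order is optimal.
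\end{abstract}

\maketitle

\section{Introduction}

By the J{\o}rgensen--Thurston Theorem \cite{Th}, the orientable hyperbolic $3$-manifolds of volume at most $V$ are Dehn fillings of finitely many manifolds. Liu \cite[Theorem 1.1]{Liu} found a counterpart for homomorphisms. Given a finitely generated group $G$ and $V>0$, he produced finitely many Dehn extensions through which all homomorphisms from $G$ to torsion-free Kleinian groups of covolume at most $V$ factor. He asked what can be said when the covolume is not bounded. Here a \emph{Kleinian group} is any discrete subgroup of $\mobgp$, and a \emph{lattice} is one of finite covolume.

We remove both hypotheses on the target.

\begin{theorem}\label{main}
For every finitely generated group $G$ there are finitely many Dehn extensions of lattices, $R_1,\dots,R_k$, such that every homomorphism $\phi$ from $G$ to any Kleinian group $H$ is a composition
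$$G\longrightarrow R_i\stackrel{\iota}{\longrightarrow} H'\longrightarrow H,$$
where $\iota$ is an extended-filling epimorphism onto a lattice $H'$. Moreover:
\begin{enumerate}
\item If $H$ is torsion-free, then $R_i$ and $H'$ can be taken torsion-free.
\item Given $V>0$, the list can be chosen so that, whenever $H$ has covolume at most $V$, the last arrow is the identity, $R_i$ extends a lattice of covolume at most $V$, and $i$ and $\iota$ do not depend on $\phi$.
\end{enumerate}
\end{theorem}

The torsion-free case of (2) is Liu's theorem. For general $H$, the map $R_i\to H$ has to depend on $\phi$: otherwise it would be onto when $G=\ZZ$, whereas lattices have unbounded rank. For torsion-free targets the $R_i$ are toral relatively hyperbolic, so, as in \cite{Liu}, the first arrow is described by the Makanin--Razborov diagrams of Groves \cite{Gr}.

The volume hypothesis can be dropped because it holds automatically after a factorization. For a finitely presented group $G$, let $s(G)\geq1$ be the least number of relators in a nonempty presentation whose relators are words of length three, not necessarily reduced, and involve all the generators. This is linearly bounded by the total length of any presentation, generators included.

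\begin{theorem}\label{linear}
There is a universal constant $C$ such that every homomorphism from a finitely presented group $G$ to a Kleinian group $H$ factors through a lattice of covolume at most $C\,s(G)$. The lattice can be taken torsion-free if $H$ is.
\end{theorem}

No sublinear bound is possible (Remark \ref{sharp}). We also obtain a finiteness property for limits of Kleinian groups.

\begin{cor}\label{limit}
Let $Q$ be a finitely generated group, each finite subset of which injects under some homomorphism from $Q$ to a Kleinian group. Then $Q$ is finitely presented.
\end{cor}

Discreteness is essential, since $\mobgp$ contains $\ZZ\wr\ZZ$.

Besides \cite{Liu}, the closest earlier work is that of Liang \cite{Lia}, who proved analogues of Theorem \ref{main} and Corollary \ref{limit} for Fuchsian groups. Dehn extensions come from the work of Agol and Liu \cite{AL}. They bounded the volume of a hyperbolic $3$-manifold whose group is a quotient of $G$ when $b_1(G)=1$, following Cooper's inequality \cite{Co} (cf.~\cite{DP}). In general the volume of such a quotient is unbounded, as the two-bridge knot groups show. Groves, Hull and Liang \cite{GHL} proved that $3$-manifold groups form an equationally Noetherian family, and we use the resulting chain condition.

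We first show that a homomorphism is carried by a suborbifold of linearly bounded complexity (Section \ref{Sec-carrier}). We then turn that suborbifold into a finite-volume hyperbolic orbifold, which proves Theorem \ref{linear} (Section \ref{Sec-lattice}). An orbifold version of the drilling argument of \cite{AL} gives Theorem \ref{main} for finitely presented groups (Section \ref{Sec-fp}), and the method of \cite{Liu} gives the finitely generated case (Section \ref{Sec-fg}).

\section{Preliminaries}

This section fixes terminology and states the standard results that we need. Constants implied by $O(\cdot)$, or by the word ``bounded'' in an estimate, are universal.

\subsection{Dehn fillings and Dehn extensions}

Let $\Gamma$ be a lattice with cusp representatives $P_1,\dots,P_q$, and let $\Lambda_j\cong\ZZ^2$ be the translation subgroup of $P_j$. A \emph{slope-tuple} $\zeta$ consists of elements $\zeta_j\in\Lambda_j$, where $\zeta_j$ must be trivial unless $P_j$ is $\Lambda_j$ or $\Lambda_j\rtimes\{\pm1\}$. We do not require $\zeta_j$ to be primitive. The orbifold Dehn filling along $\zeta$ has fundamental group $\Gamma_\zeta=\Gamma/\langle\!\langle\zeta_1,\dots,\zeta_q\rangle\!\rangle$.

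Call a sequence $\zeta(n)$ \emph{divergent} if, for each $j$, the elements $\zeta_j(n)$ are either all trivial, or all nontrivial and eventually outside every finite set. The following are the orbifold forms of the J{\o}rgensen--Thurston Theorem and of the Hyperbolic Dehn Filling Theorem (\cite{DM}, cf.~\cite{JM,Th}).

\begin{theorem}\label{JT}
\begin{enumerate}
\item Every sequence of complete orientable hyperbolic $3$-orbifolds of volume at most $V$ has a subsequence obtained by filling one such orbifold along a divergent sequence of slope-tuples.
\item For any lattice and any divergent sequence, the filled orbifolds are eventually hyperbolic of finite volume. The filling pieces can be taken to be disjoint tubes about geodesics, with radii tending to infinity.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $m\geq1$. If $\zeta_j$ is trivial, put $\tilde P_j=P_j$. Otherwise put
$$\tilde P_j=\langle P_j,\tau_j\mid \tau_j^m=\zeta_j,\ \ p\tau_jp^{-1}=\tau_j^{\pm1}\ (p\in P_j)\rangle,$$
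with the plus sign exactly when $p\in\Lambda_j$. The \emph{Dehn extension} $\Gamma^{e(\zeta,m)}$ is obtained by amalgamating each $\tilde P_j$ to $\Gamma$ along $P_j$. Killing the $\tau_j$ defines the \emph{extended-filling epimorphism} $\Gamma^{e(\zeta,m)}\to\Gamma_\zeta$.
\end{definition}

If the filled orbifold is a manifold, then $\Gamma$ is torsion-free and the nontrivial $\zeta_j$ are primitive. In that case $\Gamma^{e(\zeta,m)}$ is torsion-free, and it is a Dehn extension in the sense of \cite{AL,Liu}.

Suppose that $\zeta$ and $\zeta'$ have the same trivial components and that $\zeta'_j=\zeta_j\lambda_j^m$ with $\lambda_j\in\Lambda_j$. We then call them \emph{congruent}, and identify the two Dehn extensions by $\tau_j'=\tau_j\lambda_j$. Thus one Dehn extension has many extended fillings.

\subsection{Three-dimensional orbifolds}

Our orbifolds are orientable, and we follow the terminology of \cite{BMP}. \emph{Spherical}, \emph{toric}, \emph{discal} and \emph{solid toric} orbifolds are finite quotients of the sphere, the torus, the ball and the solid torus. Triangulations have the singular locus as a subcomplex. For a Kleinian group $H$, let $\mathcal O$ be $\HH^3/H$ with a toric boundary component added at the end of each rank-two cusp.

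We use the following standard facts and consequences of geometrization \cite{BLP,BMP,KL}.
\begin{enumerate}[(F1)]
\item $\mathcal O$ is irreducible, and each incompressible toric suborbifold cuts off a collar of a component of $\partial\mathcal O$.
\item Finite orientation-preserving PL actions on a $3$-ball are conjugate to linear ones.
\item If a compact connected irreducible $3$-orbifold has a non-toric boundary component, and its incompressible toric suborbifolds are boundary parallel, then its interior has a complete hyperbolic structure.
\item Let $M$ be a compact connected $3$-orbifold whose universal cover is a contractible manifold, and whose boundary components, if any, are toric and $\pi_1$-injective. If $\pi_1(M)$ is not virtually abelian and all its $\ZZ^2$ subgroups are peripheral, then the interior of $M$ is hyperbolic of finite volume.
\end{enumerate}

\subsection{Lifting homomorphisms}\label{Subsec-lift}

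Let $H$ act on a cell complex $E$. For a component $E_0$, let $\pi(E_0)$ be the group of pairs $(h,\hat h)$, where $h\in H$ preserves $E_0$ and $\hat h$ lifts $h$ to the universal cover of $E_0$. This is the fundamental group of a component of the Borel construction, so van Kampen's theorem applies to it. For the actions on $3$-manifolds considered below, it is the orbifold fundamental group of the quotient.

We say that $\phi:G\to H$ \emph{lifts to} $E$ if some simply connected $G$-complex has a $\phi$-equivariant map to $E$. In that case $\phi$ factors through the projection $\pi(E_0)\to H$ for some component $E_0$.

Suppose that $G$ is finitely presented and $H$ is Kleinian. Let $K$ be a presentation complex made of $s(G)$ triangles, with universal cover $\hat K$. Choose $o\in\HH^3$ and send the vertex $g$ of $\hat K$ to $\phi(g)o$. Extend linearly over triangles in the hyperboloid model, and project radially to the hyperboloid. This gives an equivariant \emph{straight map} $f:\hat K\to\HH^3$. Each triangle goes to a possibly degenerate geodesic triangle, of area less than $\pi$, and the preimage of a convex set in each triangle is convex.

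\section{Carriers of bounded complexity}\label{Sec-carrier}

The aim of this section is to locate a homomorphism in a small part of $\mathcal O$.

\begin{definition}
A \emph{carrier} is a compact, possibly disconnected $3$-suborbifold $N\subset\mathcal O$ meeting $\partial\mathcal O$ in a union of components. Its \emph{frontier} is $\partial N\setminus\partial\mathcal O$. It has \emph{complexity at most $t$} if it is the union of compact $3$-suborbifolds $N_0$ and $U$, meeting along common boundary components, such that:
\begin{enumerate}
\item $N_0$ contains the frontier and is triangulated with at most $t$ tetrahedra;
\item $U$ contains $N\cap\partial\mathcal O$, and its components have virtually abelian fundamental groups.
\end{enumerate}
\end{definition}

Let $\tilde N$ be the preimage of $N$ in $\HH^3$. A \emph{gap} is a compact segment of a rotation axis of $H$ that meets $\tilde N$ exactly in its two endpoints. A point of $\partial\tilde N$ is an endpoint of at most one gap. For each gap $\gamma$, attach an abstract handle $D^2\times\gamma$ to $\tilde N$ along small discs about the endpoints, equivariantly. Call the resulting $H$-manifold $\tilde W$, and put $W=\tilde W/H$. Thus $W$ is obtained from $N$ by attaching quotients of $D^2\times I$ by cyclic or dihedral groups. If $H$ is torsion-free then $W=N$.

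We say that $N$ \emph{carries $\phi$ with $a$ arcs} if $\phi$ lifts to a space obtained from $\tilde W$ by attaching $a$ free $H$-orbits of arcs at their endpoints.

\begin{prop}\label{carrier}
Let $G$ be finitely presented, with $s=s(G)$, and let $H$ be a lattice. Every $\phi:G\to H$ is carried, with $O(s)$ arcs, by a carrier of complexity $O(s)$.
\end{prop}

We start with a form of the thick--thin decomposition. Write $B_r$ for the closed $r$-neighborhood of a set $B$.

\begin{lemma}\label{thick}
There is a function $\nu$ such that every lattice $H$ admits the following invariant data:
\begin{enumerate}
\item a family $\mathcal B$ of closed horoballs and tubes, pairwise at distance at least $10$; points outside their interiors are called \emph{thick};
\item a set $\mathcal E$ of thick points, within distance $1$ of every thick point;
\item convex polyhedra $B^+$ with $B_2\subset B^+\subset B_3$, for $B\in\mathcal B$, each projecting to a solid toric suborbifold or a cusp neighborhood;
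\item a triangulation of $X_0=\HH^3\setminus\bigcup\operatorname{int}B^+$, descending to $X_0/H$, by simplices of diameter at most $2$.
\end{enumerate}
For every thick point $x$, at most $\nu(r)$ elements of $H$ move $x$ by at most $r$. The $r$-ball about $x$ contains at most $\nu(r)$ points of $\mathcal E$ and meets at most $\nu(r)$ simplices.
\end{lemma}

\begin{proof}
Let $\epsilon$ be a Margulis constant for Kleinian groups. For a set $\xi$ of one or two points at infinity, let $U_\xi$ consist of the points moved at most $\epsilon$ by some element of $H$ that has fixed set $\xi$ and order greater than $6$, possibly infinite. In a discrete elementary group, all elements of order greater than $6$ have the same fixed set. Hence the nonempty $U_\xi$ are disjoint horoballs and tubes. Discard the tubes of radius less than $6$, and shrink the remaining sets by $5$. This defines $\mathcal B$.

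Conjugate so that a given thick point is a fixed base point $o$. A nontrivial element sufficiently close to the identity has order greater than $6$ and moves each point of the $7$-ball about $o$ by at most $\epsilon$. If it belonged to $H$, that ball would lie in some $U_\xi$, and $o$ would not be thick. So $H$ meets a fixed identity neighborhood trivially, and packing in $\mobgp$ bounds the number of elements moving $o$ by at most $r$.

Fix a small universal $\delta\in(0,1)$. In $\HH^3/H$, choose a maximal $\delta$-separated subset of the thick part, and another of its boundary. Let $\mathcal E$ be the preimage of their union. The bound for $\mathcal E$ follows from packing and the preceding paragraph.

For $p\in\mathcal E\cap\partial B$, take the half-space that contains $B_2$ and is tangent to it on the normal ray from $p$. Let $B^+$ be the intersection of these half-spaces. The point at height $3$ above $p$ is at distance $1$ from the half-space of $p$. Our tubes have radius at least $1$, so for small $\delta$ every point of $\partial B_3$ is at distance less than $1$ from such a point. Thus $B^+\subset B_3$. A plane tangent to $B_2$ leaves $B_3$ within bounded distance of the point of tangency, so each face of $B^+$ lies within bounded distance of its point $p$. Normal rays identify $\partial B^+$ with $\partial B$, which gives (3).

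Cut each Voronoi cell of $\mathcal E$ along the planes of those faces of the $B^+$ that meet it. The thick points of a cell are within $\delta$ of its center, so boundedly many planes are used. The pieces lying in $X_0$ are convex polyhedra of diameter at most $2\delta$ with boundedly many faces. Together with the $B^+$ they tile $\HH^3$. The two-dimensional intersections of pairs of tiles are convex polygons. Subdividing their edges at all vertices and crossing points gives an invariant cell structure on $X_0$. Its second barycentric subdivision has the required properties.
\end{proof}

Call the members of $\mathcal E$ and of $\mathcal B$ \emph{sites}. For a nonempty set $S$ of sites, put
$$\Omega_S=\{x\in\HH^3: d(x,v)<2\text{ for all }v\in S\}.$$
This set is convex, and it is empty if $|S|>n$, where $n=\nu(4)+1$. Let $Y$ be the simplicial complex whose vertices are the sets $S$ with $\Omega_S\neq\emptyset$, and whose simplices are the chains under inclusion. The group $H$ acts on $Y$ without inversions. Each edge has a vertex containing a point of $\mathcal E$, so edge stabilizers have order at most $\nu(4)$.

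The next lemma is an averaging argument in the manner of Federer and Fleming. Its role is similar to that of the canonical representatives of Rips and Sela \cite{RS}.

\begin{lemma}\label{few}
There is an invariant subcomplex $Y_2\subset Y$, with $O(s)$ orbits of vertices, such that $\phi$ lifts to $Y^{(1)}\cup Y_2$.
\end{lemma}

\begin{proof}
For $x\in\HH^3$, list the numbers $\max\{0,2-d(x,v)\}$, over all sites $v$, as $a_1(x)\geq a_2(x)\geq\cdots$. Each $a_i$ is invariant and $1$-Lipschitz, with $a_1\geq1$ and $a_{n+1}=0$. Put $g_i=a_i-a_{i+1}$ for $1\leq i\leq n$. Where $g_i>0$, the set $S_i(x)$ of the $i$ sites nearest to $x$ is a well-defined, locally constant vertex of $Y$.

Fix $w\in[0,\frac1{2n}]^n$, and say that $i$ \emph{wins} at $x$ if it maximizes $g_i(x)+w_i$. Since $\sum g_i\geq1$, a winner has $g_i(x)\geq\frac1{2n}$. Thus
$$\sigma(x)=\{S_i(x): i\text{ wins at }x\}$$
is a simplex of $Y$. It depends equivariantly on $x$, and $\sigma(x')\subset\sigma(x)$ for all $x'$ near $x$.

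Let $f$ be a straight map, and let $\Delta_1,\dots,\Delta_s$ be the images of one lift of each triangle of $K$. Choose $w$ uniformly at random. Distinct indices $i,j,k$ can all win at $x$ only if
$$(g_i-g_j,\,g_i-g_k)(x)=(w_j-w_i,\,w_k-w_i).$$
On $\Delta_l$, the left side is a Lipschitz map to $\RR^2$ with Jacobian at most $16$. The right side has probability density at most $4n^2$. By the area formula, the expected number of solutions in $\Delta_l$ is at most $64\pi n^2$. We can therefore fix $w$ so that at most $64\pi n^5s$ points of $\bigcup\Delta_l$ have three or more winners. Let $Y_2$ be the union of the translates of their simplices $\sigma(x)$.

Now $\sigma(f(z))\subset Y^{(1)}\cup Y_2$ for all $z\in\hat K$. The sets $\{z':\sigma(f(z'))\subset\sigma(f(z))\}$ form an invariant open cover of $\hat K$. Subdivide $K$ so that each simplex of $\hat K$ lies in one of them. Since $G$ acts freely, we can equivariantly send each vertex $z$ to a vertex of $\sigma(f(z))$. This defines a simplicial map $\hat K\to Y^{(1)}\cup Y_2$.
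\end{proof}

\begin{proof}[Proof of Proposition \ref{carrier}]
By Lemma \ref{few}, $\phi$ factors through $\pi(Y')\to H$ for a component $Y'$ of $Y^{(1)}\cup Y_2$. Let $G'$ be the image of $G$ in $\pi(Y')$; it is generated by $3s$ elements. In the universal cover $\hat Y$ of $Y'$, collapse each component of the preimage of $Y_2$ to a point. The result is a tree $\mathcal T$. The subcomplex $\hat Y_u$ lying over a vertex $u$ is simply connected. The edge stabilizers of $\mathcal T$ in $G'$ inject into $H$ and have order at most $\nu(4)$.

We apply Linnell's accessibility theorem \cite{Lin}, in the quantitative form given by \cite[Theorem 1]{We}. A minimal graph of groups with $r$-generated fundamental group and edge groups of order at most $c$ has at most $3cr$ edges, once one undoes subdivision at the valence-two vertices whose group equals both edge groups. Hence a minimal $G'$-invariant subtree of $\mathcal T$ is cut by $O(s)$ orbits of \emph{essential} vertices into $O(s)$ orbits of segments, each fixed pointwise by its stabilizer. The subtree may be a single vertex.

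Mark the vertices of $Y$ that lie under $\hat Y_u$ for essential $u$, together with their $H$-translates. They form $O(s)$ orbits. We construct a carrier with $\Omega_S\subset\tilde N$ for all marked $S$.

For marked $S$, either $S=\{B\}$ and $\Omega_S\subset B^+$, or $\Omega_S$ lies in a ball of radius $2$ about a thick point. So $O(s)$ orbits of tetrahedra of $X_0$ meet these sets. Let $X_1$ be the regular neighborhood of their union in the second barycentric subdivision of $X_0$. Let $\tilde N$ be the union of $X_1$ and all the $B^+$ that meet $X_1$ or a marked $\Omega_S$. These $B^+$ form $O(s)$ orbits. Let $N$ be the closure of $\tilde N/H$ in $\mathcal O$.

The image of each chosen $\partial B^+$ is a torus, or a sphere with at most four cone points. If its part outside $X_1/H$ has $b$ boundary edges, that part can be retriangulated relative to its boundary with $O(b+1)$ triangles. Do this, and add to $X_1/H$ a product collar inside the image of each chosen $B^+$. The resulting suborbifold $N_0$ has $O(s)$ tetrahedra and contains the frontier. The rest of $N$ consists of solid toric pieces and collars of $\partial\mathcal O$. Thus $N$ has complexity $O(s)$.

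It remains to lift $\phi$. For a vertex $y$ of $\hat Y$, let $\Omega_y$ be the convex set of its image in $Y$. The sets belonging to the vertices of a simplex are nested. For essential $u$, the sets $\Omega_y$ with $y\in\hat Y_u$ therefore lie in one component of $\tilde N$; let $\hat N_u$ be a copy of its universal cover. As $\hat Y_u$ is simply connected, there are lifts $\hat\Omega_y\subset\hat N_u$ that are nested along every edge, and any one of them determines the others. For $g\in G'$, the image of $g$ in $H$ has a unique lift $\hat N_u\to\hat N_{gu}$ taking each $\hat\Omega_y$ to $\hat\Omega_{gy}$. This defines an action of $G'$ on $\bigsqcup\hat N_u$.

Let $[u,u']$ be one of our segments, with finite stabilizer $J$. Its first and last edges end at vertices $y\in\hat Y_u$ and $y'\in\hat Y_{u'}$ fixed by $J$. By convexity, $J$ fixes a point of $\hat\Omega_y$ and a point of $\hat\Omega_{y'}$. Join these points by an arc. Doing so equivariantly for all segments produces a simply connected $G'$-space.

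Map each $\hat N_u$ to $\tilde N$ by the covering projection. Let $p,p'\in\tilde N$ be the images of the ends of an arc as above. If $J\neq1$, the geodesic $[p,p']$ is a point or lies on a rotation axis. It is then a concatenation of gaps and segments in $\tilde N$, so it defines a $J$-fixed path in $\tilde W$, to which we map the arc. If $J=1$, attach to $\tilde W$ a free orbit of arcs joining the translates of $p$ and $p'$, and use it for this orbit of segments. This lifts $\phi$ with $O(s)$ arcs.
\end{proof}

\section{From carriers to lattices}\label{Sec-lattice}

Theorem \ref{linear} will follow from Proposition \ref{carrier} and the next statement, whose proof occupies most of this section.

\begin{prop}\label{lattice}
Let $H$ be any Kleinian group. If $\phi:G\to H$ is carried with $a$ arcs by a carrier of complexity at most $t$, then $\phi$ factors through a lattice of covolume $O(t+a)$. The lattice is torsion-free if $H$ is.
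\end{prop}

\subsection{Removing spheres and tori}

We use an orbifold version of the classical re-embedding that unknots a knotted hole. A \emph{pinch} of a compact suborbifold $Z\subset\mathcal O$ is a map $q:\mathcal O\to\mathcal O$, induced by an $H$-equivariant self-map of $\HH^3$ and supported in a discal suborbifold, with the following property. For some solid toric suborbifold $Z'$, it sends $Z$ into $Z'$ and maps the closure of $\mathcal O\setminus Z$ homeomorphically to the closure of $\mathcal O\setminus Z'$.

\begin{lemma}\label{toric}
Every toric suborbifold $T$ in the interior of $\mathcal O$ cuts off a compact suborbifold $Z$ that is a collar of a boundary component, is solid toric, or admits a pinch.
\end{lemma}

\begin{proof}
By (F1) we may assume that $T$ has a compressing disc $\Delta$. Let $k$ be the order of its cone point, with $k=1$ if there is none. Turnovers contain no essential curves, so $T$ is a torus or a pillow $S^2(2,2,2,2)$. Surgery along $\Delta\times I$ turns a torus into one sphere $S^2(k,k)$, and a pillow into two spheres $S^2(2,2,k)$. Each of these bounds a discal suborbifold. If none of those contains $\Delta\times I$, their union with $\Delta\times I$ is solid toric and is bounded by $T$.

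Otherwise, let $D$ be one that contains $\Delta\times I$. In the pillow case, the other sphere bounds a discal suborbifold $D'\subset D$; in the torus case put $D'=\emptyset$. Let $Z$ be the closure of $D\setminus((\Delta\times I)\cup D')$. Write $D=\hat D/J$, with $\hat D\subset\HH^3$ a ball. The preimage of $(\Delta\times I)\cup D'$ is a single tunnel $D^2\times I$ joining two discs of $\partial\hat D$. (In the pillow case it consists of a ball and two lifts of $\Delta\times I$.) So the preimage $Z^\sharp$ of $Z$ is a knot exterior. Enlarge $D$ by a collar.

Let $\lambda$ be the slope on $\partial Z^\sharp$ that is null-homologous in $Z^\sharp$. It is preserved by $J$, so the action on $\partial Z^\sharp$ extends over a solid torus with meridian $\lambda$. Let $Z'$ be the quotient of that solid torus. Killing the commutator subgroup of $\pi_1(Z^\sharp)$ in $\pi_1(Z)$ gives $\pi_1(T)/\langle\lambda\rangle=\pi_1(Z')$. The last group acts affinely on the convex universal cover $D^2\times\RR$. A partition of unity therefore extends the identity of $T$ to an orbifold map $Z\to Z'$.

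The slope $\lambda$ meets the meridian of the tunnel once. Hence replacing $Z^\sharp$ by the solid torus turns $\hat D$ into another ball with a $J$-action. By (F2) and coning, the identity of the boundary extends to an equivariant homeomorphism from this ball to $\hat D$. The composite self-map of $\hat D$, extended equivariantly to its translates and by the identity elsewhere, is a pinch.
\end{proof}

\begin{lemma}\label{simplify}
For every carrier $N$ there are a carrier $N'$ and a finite composition of pinches $q$ such that:
\begin{enumerate}
\item $N^*=q^{-1}(N')$ is the union of $N$ and some components of $\mathcal O\setminus N$, and $q$ maps the closure of $\mathcal O\setminus N^*$ homeomorphically to the closure of $\mathcal O\setminus N'$;
\item the fundamental group of each component of $N^*\setminus N$ has virtually abelian image in that of the corresponding component of $N'$;
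\item $N'$ is irreducible, and each incompressible toric suborbifold of $N'$ cuts off, inside $N'$, a collar of a component of $\partial\mathcal O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a spherical or toric suborbifold $T$ in the interior of $N$ violates (3). Let $Z$ be the region given by (F1) or Lemma \ref{toric}. If $Z$ is discal, solid toric or a collar, replace $N$ by $N\cup Z$. Otherwise pinch $Z$, and replace $N$ by $q(N)\cup Z'$. Any complementary component absorbed in this move is sent into a piece with virtually abelian fundamental group. So (1) and (2) hold after any number of moves, and it suffices to show that the process stops.

A move with $Z\not\subset N$ reduces the finite number of complementary components, and the other moves preserve that number. In an infinite process we would eventually always have $Z\subset N$. Since $T$ violates (3), such a move is a pinch along an incompressible toric suborbifold. It is surjective on the fundamental group of the component concerned, because $\pi_1(T)\to\pi_1(Z')$ is onto. It is not injective, because $\pi_1(T)$ injects before the move and not after it.

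We would thus get an infinite chain of proper epimorphisms between compact $3$-orbifold groups, compatible with their maps to $H$. Their common image in $H$ has a torsion-free subgroup of finite index, by Selberg's lemma. Local groups inject into $H$, so the preimages of this subgroup are groups of compact $3$-manifolds. They again form an infinite chain of proper epimorphisms. But by \cite{GHL}, every infinite chain of epimorphisms between compact $3$-manifold groups contains an isomorphism.
\end{proof}

\subsection{Closing up the frontier}

The following construction is the reflection trick of Thurston and Davis \cite{Dav}. Let $W$ be a compact connected $3$-orbifold, and let $F$ be a nonempty triangulated union of boundary components. Subdivide $F$ barycentrically, and then apply Dranishnikov's subdivision \cite{Dr,PS}. The latter replaces each triangle by a fixed symmetric pattern with nine vertices, and it makes any simplicial $2$-complex flag with no induced $4$-cycles.

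Color each vertex by its position in the pattern, using the ordering of vertices given by the barycentric subdivision. Adjacent vertices get different colors. Let $F_i$ be the union of the dual cells of the vertices of color $i$. Writing $e_i$ for the standard generators of $(\ZZ/2)^9$, put
$$M(W)=\big((\ZZ/2)^9\times W\big)\big/\!\sim,\qquad (g,x)\sim(g+e_i,x)\ \text{ for }x\in F_i.$$
This is an orientable orbifold that retracts onto $W$. It is a manifold if $W$ is.

\begin{lemma}\label{reflect}
Suppose that the universal cover $\hat W$ is a contractible manifold, that the components of $\partial W\setminus F$ are toric and $\pi_1$-injective, and that every $\ZZ^2$ in $\pi_1(W)$ is conjugate into one of them. Then the interior of $M(W)$ is hyperbolic of finite volume.
\end{lemma}

\begin{proof}
Let $L$ be the triangulated preimage of $F$ in $\hat W$. It is flag and has no induced $4$-cycles. Let $A$ be the right-angled Coxeter group of $L$. Gluing copies of $\hat W$, indexed by $A$, along the dual cells gives a contractible manifold $\hat M$ \cite{Dav}: in order of word length, each copy is attached along a disc. The group $A\rtimes\pi_1(W)$ acts on $\hat M$, and $M(W)$ is the quotient by $A_0\rtimes\pi_1(W)$, where $A_0$ is the kernel of the coloring $A\to(\ZZ/2)^9$.

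The boundary of $M(W)$ consists of copies of $\partial W\setminus F$, which are $\pi_1$-injective by the retraction. The link of a vertex of $L$ is an induced cycle of length at least five, so $A$ is not virtually abelian. By (F4), it remains to show that any $P\cong\ZZ^2$ in $A\rtimes\pi_1(W)$ preserves a component of $\partial\hat M$.

Let $\Sigma$ be the Davis cube complex of $A$, whose vertex links are copies of $L$. The group $A\rtimes\pi_1(W)$ acts on it, and the vertex stabilizers are the conjugates of $\pi_1(W)$. All other points have finite stabilizers, since $\pi_1(W)$ acts properly on $L$. By Gromov's no-square criterion \cite[4.2.C]{Gro}, $\Sigma$ is CAT$(-1)$ when built from sufficiently small regular hyperbolic cubes. One size suffices, because $L$ is locally finite and cocompact. As there are finitely many shapes of cells, the cellular isometries are semisimple and their translation lengths form a discrete set \cite{Br}.

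If $P$ contained a hyperbolic isometry, it would act on its unique axis by a discrete group of translations. An infinite subgroup would then fix the axis pointwise, which is impossible. So a nontrivial element of $P$ is elliptic. Its fixed set is convex and consists of vertices, so it is a single vertex, which $P$ must fix. Thus $P$ is conjugate into $\pi_1(W)$, and the hypothesis finishes the proof.
\end{proof}

\subsection{The volume estimate}

Let $v_3$ be the volume of a regular ideal tetrahedron.

\begin{lemma}\label{volume}
Let $g:M^*\to M$ be a degree-one map of compact oriented $3$-manifolds that restricts to a homeomorphism of the boundaries, where the interior of $M$ is connected and hyperbolic of finite volume. Suppose that $M^*$ is the union of compact submanifolds $M_0$ and $U\supset\partial M^*$, meeting along common boundary components. If $M_0$ is triangulated with $t$ tetrahedra, and each component of $U$ has virtually abelian image in $\pi_1(M)$, then $\vol(M)\leq v_3t$.
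\end{lemma}

\begin{proof}
Extend the triangulation over $U$, lift it to the universal cover, and cone off each boundary component of the cover. Send each cone point to the parabolic fixed point determined by $g$. Send the other vertices equivariantly to any points of $\HH^3\cup S^2_\infty$, and sum the signed volumes of the resulting straight tetrahedra, one from each orbit. Signed volume is an invariant alternating cocycle on $\HH^3\cup S^2_\infty$, so the sum does not depend on the points chosen. For the points given by a lift of $g$, it equals $\deg(g)\vol(M)$, by Thurston's straightening \cite[Chapter 6]{Th}.

A torsion-free virtually abelian Kleinian group fixes a point at infinity. We may therefore send all vertices in each component of the preimage of $U$ to a single point. If the component meets the boundary, its group has rank-two parabolic image, and that point is also the image of the adjacent cone points. Every tetrahedron outside $M_0$ now has volume zero.
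\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
Let $N=N_0\cup U$ be the carrier, and take $q$, $N^*$, $N'$ from Lemma \ref{simplify}. Outside $N_0$, the orbifold $N^*$ consists of pieces with virtually abelian image in the fundamental groups of $N'$.

Suppose first that $N'=\mathcal O$. Then $H$ is a lattice. The map $q$ has degree one and lifts to a manifold cover of some finite degree $d$. Lemma \ref{volume} gives $d\vol(\mathcal O)\leq v_3dt$, so $H$ itself is the required lattice.

Otherwise every component of $N'$ has nonempty frontier. By Lemma \ref{simplify}(3), a component with a toric frontier component is solid toric or a collar. Any other component has hyperbolic interior, by (F3). In all cases its universal cover is a contractible manifold, and each $\ZZ^2$ in its group is conjugate into a component of $N'\cap\partial\mathcal O$.

Each gap of $N$ runs through one component of $\mathcal O\setminus N$. If that component lies in $N^*$, map the handle of the gap to a thin neighborhood of the gap, and then into $N'$ by $q$. Transfer all other handles to $N'$, using the homeomorphism of frontiers given by $q$, and call the result $W'$. We obtain an equivariant map $\tilde W\to\tilde W'$. By Subsection \ref{Subsec-lift}, $\phi$ factors through the free product of the groups of some components of $W'$ with a free group of rank at most $a$.

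There are at most $t$ components. Attach at most $t+a$ ordinary $1$-handles to $W'$, away from $\partial\mathcal O$, to get a connected orbifold $W''$ whose group has this free product as a free factor. All our handles are attached along $2$-discs modulo finite groups. So the universal cover of $W''$ is a tree of contractible manifolds glued along discs, and every $\ZZ^2$ in $\pi_1(W'')$ is conjugate into a component of $N'$. Lemma \ref{reflect}, with $F=\partial W''\setminus\partial\mathcal O$, shows that $\pi_1(M(W''))$ is a lattice. It retracts onto $\pi_1(W'')$, so $\phi$ factors through it. It is torsion-free if $H$ is.

To bound its covolume, attach the same handles to $N^*$, obtaining $W^*$. There are $O(t+a)$ handles, since the cone points of the frontier are vertices of $N_0$. Each handle needs boundedly many tetrahedra, whatever its cone orders. So the union of $N_0$ and the handles has a triangulation with $O(t+a)$ tetrahedra. Use the induced triangulation of $F$ to form both $M(W^*)$ and $M(W'')$.

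The map $q$ extends to a map $W^*\to W''$ that is a homeomorphism on the boundary. It therefore gives a degree-one map $M(W^*)\to M(W'')$, injective on local groups. The source consists of a part with $O(t+a)$ tetrahedra and of disjoint pieces with virtually abelian image. Pull back a finite manifold cover of the target, apply Lemma \ref{volume}, and divide by the degree of the cover. This gives $\vol(M(W''))=O(t+a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
A compact $3$-suborbifold of $\HH^3/H$ containing the image of a straight map carries $\phi$ with no arcs. By Proposition \ref{lattice}, $\phi$ factors through some lattice $H_1$, torsion-free if $H$ is. Now apply Propositions \ref{carrier} and \ref{lattice} to the homomorphism $G\to H_1$.
\end{proof}

\begin{remark}\label{sharp}
Let $G_d$ have index $d$ in a fixed cocompact torsion-free lattice $G_1$. Then $s(G_d)\leq d\,s(G_1)+1$. Suppose that the identity of $G_d$ factors through a lattice $H'$. The image of $G_d$ in $H'$ has cohomological dimension three, so it is cocompact and of finite index. The retraction onto it has finite, hence trivial, kernel. By Mostow rigidity, $H'$ has covolume $d\vol(\HH^3/G_1)$. So the linear order in Theorem \ref{linear} cannot be improved.
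\end{remark}

\section{The finitely presented case}\label{Sec-fp}

We now treat targets of bounded covolume, allowing torsion. Together with Theorem \ref{linear}, this gives Theorem \ref{main} for finitely presented groups.

\begin{prop}\label{bounded}
Let $G$ be finitely presented and $V>0$. There is a finite list of Dehn extensions of lattices of covolume at most $V$ with the following property. Every lattice $H$ of covolume at most $V$ is an extended filling $\iota:R\to H$ of a member $R$ of the list, torsion-free if $H$ is, such that all homomorphisms $G\to H$ factor through $\iota$.
\end{prop}

The proof adapts \cite[Theorem 3.2]{AL}, which builds on \cite{Wh}. We phrase it in terms of a twisted Euler class, so that it covers tubes with torsion.

\begin{lemma}\label{matrix}
Put $b=2\cdot12^s$ and $m=b!$. Let $\Theta$ be an integer matrix whose columns have $\ell^1$-norm at most $3$, with equality for at most $s$ columns.
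\begin{enumerate}
\item $\ker\Theta$ is spanned over $\QQ$ by integer vectors whose entries have absolute value at most $3m^2$.
\item If an integer row vector $e$ annihilates $\ker\Theta$, then $me$ is an integer combination of the rows of $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that for any nonsingular square submatrix $S$, the entries of $S^{-1}$ are quotients of integers of absolute value at most $b$. We may assume that no permutation of rows and columns splits $S$ into diagonal blocks. Form a graph whose vertices are the rows, with one edge for each column of norm at most $2$. The edge joins the rows in which the column is nonzero, and is a loop if there is only one such row.

The other columns number at most $s$ and meet at most three rows each, so the graph has at most $2s+1$ components. Since the columns are independent, each component has at most one cycle. Consider a minor that uses only edge columns. Expanding along rows and columns with one nonzero entry leaves disjoint cycles, and each cycle or loop contributes a factor of at most $2$. So that minor is at most $2^{2s+1}$ in absolute value. Expanding along the columns of norm $3$ bounds every minor of $S$ by $3^s2^{2s+1}=b$. Cramer's rule proves the claim.

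Take $S$ of maximal size. Then $mS^{-1}$ is integral, with entries at most $m^2$ in absolute value. Each column of $\Theta$ outside $S$, with restriction $c$ to the rows of $S$, gives a kernel vector $(-mS^{-1}c,m)$, and these vectors span. This proves (1). In (2), $e$ is a combination of the rows that meet $S$, with coefficient vector $e_SS^{-1}$, where $e_S$ is its restriction to the columns of $S$. Multiplying by $m$ makes this vector integral.
\end{proof}

\begin{lemma}\label{drill}
Let $s=s(G)$, let $m$ be as above, and choose $\rho>0$ with $2(\cosh\rho-1)>3m^2s$. Suppose that $H=\Gamma_\zeta$ is a hyperbolic Dehn filling whose filling pieces are disjoint tubes of radius greater than $\rho$. Then every $\phi:G\to H$ factors through $\Gamma^{e(\zeta,m)}\to\Gamma_\zeta$.
\end{lemma}

\begin{proof}
Write each lifted tube as $B=D^2\times\RR$ in cylindrical coordinates. Its stabilizer acts orthogonally on $D^2$. Let $\mu_m$ be the group of rotations of order dividing $m$. Replace each $B$ by the mapping cylinder of
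$$\partial B=S^1\times\RR\longrightarrow(S^1/\mu_m)\times\RR.$$
The result is an $H$-space $E$. By van Kampen's theorem, $\pi(E)=\Gamma^{e(\zeta,m)}$, with $\tau_j$ represented by a circle $S^1/\mu_m$, and the projection to $H$ is the extended filling. We must show that $\phi$ lifts to $E$.

Take a straight map $f$ with vertices outside the tubes. Decrease the radii slightly, so that no edge or triangle meets a tube without meeting its interior. Let $K_1\subset K$ be the image of $f^{-1}(\bigcup B)$, and let $K_0$ be the image of $f^{-1}(\bigcup\partial B)$. The factors $D^2$ define a flat disc bundle over $K_1$. The map $f$ gives a section, which lies in the boundary circle bundle over $K_0$. The obstruction to extending this section of the circle bundle over $K_1$ is the relative Euler class
$$e\in H^2(K_1,K_0;\ZZ^w),$$
where the coefficients are twisted by the orientation of the fibres. For the quotient circle bundle with fibre $S^1/\mu_m$, the obstruction is $me$. The mapping cylinder deformation retracts equivariantly to $(S^1/\mu_m)\times\RR$. So if $me=0$, we can redefine $f$ over $K_1$ to obtain an equivariant map $\hat K\to E$.

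The pair $(K_1,K_0)$ is a relative cell complex. Its $1$-cells are the intervals in which edges meet the preimages of tubes, and its $2$-cells are the convex regions in which triangles do. Each region meets each side of its triangle in at most one interval. At most one region in a triangle meets all three sides, because disjoint regions are separated by a line, and a whole side lies in one of its closed half-planes. Thus the twisted boundary matrix $\Theta$ satisfies the hypothesis of Lemma \ref{matrix}.

On a tube of radius $r_0$ the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$. The form
$$\omega=\frac{\sinh r\,dr\wedge d\theta}{2\pi(\cosh r_0-1)}$$
is closed, vanishes on $\partial B$, and has integral one on each disc. It is invariant up to the orientation sign. So it represents the Thom class, and $f^*\omega$ represents $e$ over $\RR$. The straight triangles have total area less than $\pi s$. For a cycle $c$ as in Lemma \ref{matrix}(1), it follows that
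$$|\langle e,c\rangle|\leq\frac{3m^2\pi s}{2\pi(\cosh\rho-1)}<1.$$
An integer cochain representing $e$ therefore annihilates $\ker\Theta$. By Lemma \ref{matrix}(2), $me=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Dehn extensions are finitely presented, so we can enumerate the isomorphism classes of those that extend lattices of covolume at most $V$. If the proposition fails, there are lattices $H_n$ of covolume at most $V$ for which none of the first $n$ groups has the stated property. By Theorem \ref{JT}(1), after passing to a subsequence, $H_n=\Gamma_{\zeta(n)}$, where $\Gamma$ has covolume at most $V$ and $\zeta(n)$ is divergent. Pass to a further subsequence so that the $\zeta(n)$ are congruent for the integer $m$ of Lemma \ref{drill}. Then $R=\Gamma^{e(\zeta(n),m)}$ does not depend on $n$, and it is torsion-free if $H_n$ is. By Theorem \ref{JT}(2) and Lemma \ref{drill}, $R$ has the stated property for all large $n$. This is a contradiction.
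\end{proof}

\section{The finitely generated case}\label{Sec-fg}

We pass to finitely generated groups by the strategy of \cite{Liu}, using Kleinian quotients of Dehn extensions.

\begin{lemma}\label{residual}
A Dehn extension $R=\Gamma^{e(\zeta,m)}$ is hyperbolic relative to the groups $\tilde P_j$. Each of its nontrivial elements survives under some homomorphism to a lattice.
\end{lemma}

\begin{proof}
The group $\Gamma$ is hyperbolic relative to the $P_j$. Amalgamating a finitely generated group along a maximal parabolic subgroup gives a group hyperbolic relative to the enlarged parabolic subgroups \cite[Theorem 0.1]{Dah}. This proves the first statement.

The slope-tuples with components $\zeta_j(n)=\zeta_j^{1+mn}$ are divergent and congruent to $\zeta$. The corresponding extended fillings kill the normal subgroups $\langle\tau_j^{1+mn}\rangle$ of the $\tilde P_j$. These subgroups eventually avoid any finite set of nontrivial elements. By Osin's filling theorem \cite[Theorem 1.1]{Os}, such a sequence of quotient maps is eventually injective on any given finite set. The quotients are eventually lattices, by Theorem \ref{JT}(2).
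\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Present $G$ on finitely many generators. By Hilbert's basis theorem, finitely many of the relators define the algebraic set $\mathrm{Hom}(G,\mobgp)$. They present a group $G_0$ with an epimorphism $p:G_0\to G$ such that every homomorphism $G_0\to\mobgp$ kills $\ker p$. By Lemma \ref{residual}, every homomorphism from $G_0$ to a Dehn extension also kills $\ker p$.

Apply Proposition \ref{bounded} to $G_0$ with the volume bound $C\,s(G_0)$, obtaining $R_1,\dots,R_k$. Let $\phi:G\to H$ be a homomorphism to a Kleinian group. By Theorem \ref{linear}, $\phi\circ p$ factors through a lattice $H'$ of covolume at most $C\,s(G_0)$. The map $G_0\to H'$ factors through an extended filling $R_i\to H'$, and the resulting map $G_0\to R_i$ descends to $G$. Since $p$ is onto, this is the required factorization of $\phi$. If $H$ is torsion-free, so are $H'$ and $R_i$. For (2), add the list that Proposition \ref{bounded} gives for $G_0$ and $V$, and descend to $G$ in the same way.
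\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
By Theorem \ref{main}, there are a single Dehn extension $R$ and homomorphisms $\psi_n:Q\to R$ that are eventually injective on each finite set. The group $R$ is residually finite by Lemma \ref{residual}. It has finitely many conjugacy classes of finite subgroups, because $\Gamma$ and the $\tilde P_j$ do. So it has a torsion-free normal subgroup $R_0$ of finite index. Torsion-free subgroups of $\tilde P_j$ are abelian, so $R_0$ is toral relatively hyperbolic. After passing to a subsequence, $Q_0=\psi_n^{-1}(R_0)$ is a fixed finite-index subgroup of $Q$.

A finitely generated group that is fully residually a toral relatively hyperbolic group $R_0$ embeds in a group obtained from $R_0$ by finitely many extensions of centralizers \cite{KM}. This applies to $Q_0$, and the centralizers involved are finitely generated and abelian. Lattices are coherent \cite{Sc}, and an amalgam of coherent groups over a finitely generated virtually abelian subgroup is coherent \cite{KS}. Hence $R$, $R_0$ and these extensions of $R_0$ are coherent. So $Q_0$ is finitely presented, and therefore $Q$ is.
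\end{proof}

\section{Conclusions}

Up to factorization, a finitely generated group meets only a bounded-volume part of the class of Kleinian groups, and that part is governed by finitely many Dehn extensions. Theorem \ref{main} does not classify the remaining arrows $H'\to H$. When $G$ is free of rank two, their images already contain all two-generator Kleinian groups. We have not tried to optimize the constant in Theorem \ref{linear}. Our argument depends on three-dimensional topology, and it does not address the other question raised in \cite{Liu}, on Dehn fillings of toral relatively hyperbolic groups.

\end{document}
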